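\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,array}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\newcommand{\ul}{\underline}

\begin{document}

\title{Knots in lens spaces with $S^1\times S^2$ surgeries are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Greene, Liang, and Luecke determined the simple knots in lens spaces that surger to $S^1\times S^2$. We show that no other knot in a lens space has such a surgery. Consequently, every knot in $S^1\times S^2$ with a longitudinal lens space surgery is doubly primitive. This is the Berge conjecture for $S^1\times S^2$.

\section{Introduction}

A knot in a lens space is \emph{simple} if it is made of two arcs, one in a meridian disk of each Heegaard solid torus, where the boundaries of the disks intersect minimally. (We do not count $S^3$ or $S^1\times S^2$ as lens spaces.) Such a knot is determined by its homology class. The Berge conjecture predicts that a knot in a lens space with an $S^3$ surgery is simple. We prove the corresponding statement for $S^1\times S^2$, conjectured by Greene \cite{Gr} and by Baker, Buck, and Lecuona \cite{BBL}.

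The lens spaces that occur were found by Lisca \cite{Li} and Rasmussen (see \cite{Gr}), and a list of knots was given in \cite{BBL}. Extending work of Cebanu \cite{Ce}, Greene, Liang, and Luecke proved that this list is complete among \emph{simple} knots; this is their Spherical Theorem. They deduced the following restriction on arbitrary knots. By a \emph{core} we mean a knot isotopic to the core of a Heegaard solid torus.

\begin{thm}[{\cite[Theorems 1.5 and 6.1, Corollary 1.10]{GLL}}]\label{thm:GLL}
Suppose that a knot $K$ in a lens space $L$ has a longitudinal surgery to $S^1\times S^2$. Then $|H_1(L)|=q^2$, and the two cores can be labelled $c,c'$ so that $[c]=\pm m[c']$ and $[K]=\pm\kappa[c']$, where one of the following holds for some $\epsilon=\pm1$:
\begin{enumerate}
\item $m=dq+1$, and either $\kappa=q$, or $\gcd(d,q)=1$ and $\kappa=dq$;
\item $m=d(q-\epsilon)$ and $2q=nd-\epsilon$ with $n,d\ge3$ odd, and $\kappa\in\{q,dq\}$;
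\item $m=d(q-\epsilon)$ and $q=nd+\epsilon$ with $n\ge2$ and $d\ge3$ odd, and either $\kappa\in\{q,dq\}$, or $n=2$ and $\kappa=2q$.
\end{enumerate}
\end{thm}

Our result determines the knots themselves. It removes the hypothesis of simplicity from the Spherical Theorem.

\begin{thm}[Simplicity Theorem]\label{thm:main}
Every knot in a lens space with a Dehn surgery to $S^1\times S^2$ is simple.
\end{thm}

The dual of a longitudinal surgery on a $1$-bridge knot is doubly primitive. Together with the Spherical Theorem, this gives the following.

\begin{cor}
A knot in $S^1\times S^2$ has a longitudinal lens space surgery only if it is doubly primitive. The surgery dual is then one of the simple knots of Baker, Buck, and Lecuona, as listed in \cite[Theorem 1.4]{GLL}.
\end{cor}

\begin{remark}
The conjecture was known for non-hyperbolic knots \cite{BBL}, for tunnel number one knots by Li, Moriah, and Pinsky \cite{LMP}, and for $q\le5$ by Baldwin and Sivek \cite{BS}. We do not use these cases, but we do use Theorem~\ref{thm:GLL}. Theorem~\ref{thm:main} covers all genus zero knots that fiber. We do not treat the others, which surger to $(S^1\times S^2)\#M$ with $M\ne S^3$.
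\end{remark}

\subsection{Outline of the paper.}
The idea is to follow a core of $L$ through the surgery. Section~\ref{sec:setup} fixes notation and sorts the cores into types. Section~\ref{sec:core} uses thin position, as in \cite{Ga1,Ba}, to find a core that becomes a braid with fewer than $q$ strands in $S^1\times S^2$. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, assuming the results of the remaining sections.

In Section~\ref{sec:ruling} we observe that such a core has maximal self-linking number, so it bounds a standard disk in a symplectic plumbing. We embed the plumbing in a ruled surface, where the disk becomes a multisection. This method comes from Wendl's work on planar open books \cite{We1} and its extension to spinal open books (see \cite{MRW}). Section~\ref{sec:G} uses it to settle one type. Section~\ref{sec:iterated} uses it to show that a core of any other type is an iterated torus knot in $S^1\times S^2$. A theorem of Baker and Motegi then provides a meridian disk that meets $K$ coherently, and Section~\ref{sec:slide} turns this disk into a $1$-bridge presentation.

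\section{Setup and definitions}\label{sec:setup}

Let $K\subset L$ be a knot in a lens space with $K(\lambda)=S^1\times S^2$. If $\lambda$ is not longitudinal, then $K$ is simple by \cite[Theorem 1.1 and Corollary 1.10]{GLL}. We assume from now on that $\lambda$ is longitudinal and $|H_1(L)|=q^2$. Write $X$ for the exterior of $K$, $K'\subset S^1\times S^2$ for the dual knot, and $\N(\cdot)$ for a regular neighborhood.

\begin{thm}[\cite{Ce,BBL,HP,NV}]\label{thm:fibered}
The knot $K'$ is a closed $q$-strand braid in $S^1\times S^2$, and $K$ is Floer simple. For either orientation of $L$, the resulting rational open book with binding $K$ supports a tight contact structure.
\end{thm}

Thus there is a fibration $\theta\colon X\to S^1$ whose \emph{page} $Q$ is a planar surface bounded by $q$ coherently oriented longitudes of $K$. A knot in $X$ is \emph{braided with $y$ strands} if it is transverse to the pages and meets each one $y$ times.

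\begin{lem}\label{lem:criterion}
Suppose that a Heegaard torus meets $K$ twice, and that each of its solid tori has a meridian disk disjoint from $K$. Then $K$ is simple.
\end{lem}

\begin{proof}
Both arcs of $K$ are trivial up to local knotting, so $K=K_1\#K_2$ with $K_1\subset L$ a $1$-bridge knot and $K_2\subset S^3$. By the K\"unneth formula, $\widehat{HFK}(K_2)$ has rank one, so $K_2$ is trivial. A Floer simple $1$-bridge knot is simple \cite[Proposition 3.3]{He}.
\end{proof}

Let $c$ be either core and $c'$ the other one. Define $m\bmod q^2$ and $y\bmod q$, each up to sign, by
\[[c]=\pm m[c'],\qquad [K]=\pm yq[c'].\]
Then $\gcd(y,q)=1$. By the linking form, any representative of $c$ in $X$ satisfies $c\cdot Q\equiv\pm y\pmod q$.

\begin{lem}\label{lem:types}
We can choose $m$ and $0<y<q$ so that $c$ has one of the following \emph{types}, where $\epsilon=\pm1$ and $k\ge1$:
\begin{center}
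\begin{tabular}{ll}
$0$ & $y\le3$ and $q\equiv1\pmod y$;\\
{\rm G} & $m=yq+1$ and $q\ge3$;\\
{\rm III}$_\epsilon$ & $y=2k+1$, $q=ny+\epsilon$, $m=y(q-\epsilon)$, $n\ge2$, $(n,\epsilon)\ne(2,-1)$;\\
{\rm III}$'$ & $y=2k$, $q=4k+1$, $m=(2k+1)(q+1)$, $k\ge2$;\\
{\rm IV}$_\epsilon$ & $y=2k+1$, $2q=ny-\epsilon$, $m=y(q-\epsilon)$, $n=2l+1\ge5$;\\
{\rm V}$_\epsilon$ & $y\ge3$, $q=(2k+1)y+\epsilon$, $m=y(2q+\epsilon)$;\\
{\rm S}$_\epsilon$ & $y=4$, $q=4k+2+\epsilon$, $m=4q+2\epsilon$, $k\ge2$.
\end{tabular}
\end{center}
\end{lem}

\begin{proof}
The two cores in Theorem~\ref{thm:GLL} have invariants $(m,\kappa/q)$ and $(m^{-1},m^{-1}\kappa/q)$. In its three cases, $\pm m^{-1}$ is $1-dq$, $n(q-\epsilon)$, and $n(2q+\epsilon)$. This gives the listed types and three further possibilities, in each of which we replace $y$ by $q-y$. Type III with $(n,\epsilon)=(2,-1)$ becomes III$'$ or $0$. Type IV with $n=3$ becomes V with $k=1$, or $0$. Type S with $k=1$ becomes type $0$, with $(q,y)=(5,1)$ or $(7,3)$.
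\end{proof}

\section{Scharlemann disks and braided cores}\label{sec:core}

Let $h$ be a properly embedded arc in a $3$-manifold $U$. A \emph{Scharlemann disk of length $s\ge1$} is a properly embedded disk in $U-\N(h)$ whose boundary runs along $h$ exactly $s$ times, always in the same direction. These $s$ arcs are its \emph{corners}, and the arcs in $\partial U$ are its \emph{edges}. If the edges lie on a sphere that misses the interiors of $h$ and the disk, then a neighborhood of the sphere, the arc and the disk is a punctured lens space of order $s$. For $s\ge2$ this cannot happen in a solid torus, and for $2\le s\le q$ it cannot happen in $L$.

\begin{lem}\label{lem:disk}
Let $S$ be a Scharlemann disk of length $s\ge2$ for an arc $h$ in a solid torus $U$.
\begin{enumerate}
\item Some meridian disk of $U$ is disjoint from $h$.
\item There is an arc in $S$ joining two distinct corners which, closed up in $\N(h)$, is isotopic to the core of $U$.
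\end{enumerate}
\end{lem}

\begin{proof}
(1) Both $U-\N(h)$ and $U$ have compressible boundary. By Jaco's handle addition lemma \cite{Ja}, $\partial U-\N(h)$ compresses in $U-\N(h)$. The compressing disk is a meridian disk or cuts off a ball containing $h$, and (1) follows in either case.

(2) If $s=2$, then $S$ and a strip in $\N(h)$ form a properly embedded M\"obius band. Its core is a core of $U$.

Otherwise, take a meridian disk $\Delta$ as in (1), remove circles of intersection, and induct on $|S\cap\Delta|$. This number is positive, since $U-\N(\Delta)$ is a ball. Boundary compress $S$ along an outermost half-disk of $\Delta$. As $s\ge3$, one of the two resulting disks has at least two corners. It is a Scharlemann disk meeting $\Delta$ in fewer arcs, and any arc between its corners can be isotoped within it into $S$.
\end{proof}

We recall the graphs of \cite{CGLS}. Let $T\subset L$ be an orientable surface meeting $K$ transversely in $t>0$ points, with $\partial T$ disjoint from $Q$. The arcs of $Q\cap T$ form a graph on the capped-off page. It has $q$ vertices, around each of which the points of $K\cap T$ appear in order as labels. A \emph{Scharlemann cycle} is a disk face whose corners all run along the same arc of $K-T$. Its length is at most $q$.

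Since $\partial Q$ is coherently oriented, all vertices are parallel and no edge has the same label at both ends. Leaving each vertex by the edge with a fixed label $x$ therefore leads to an $x$-cycle. If there are no trivial loops, each side of this cycle contains a Scharlemann cycle \cite[Lemma 2.6.2]{CGLS}. So in that case \emph{there are at least two Scharlemann cycles}.

\begin{thm}\label{thm:braided}
Either $K$ is simple, or there are a core $c$ and an integer $0<y<q$ such that $c$ is isotopic in $L$ both to a knot braided with $y$ strands and to one braided with $q-y$ strands.
\end{thm}

\begin{proof}
A knot on a Heegaard torus is $1$-bridge, so we may assume that $K$ is not isotopic into one. Thin position then gives a Heegaard torus $T$ that meets $K$, such that no arc of $Q\cap T$ is boundary parallel in $Q$ (\cite[Lemma 4.4]{Ga1}; see also \cite{Ri,Ba}). Let $S\subset Q$ be a Scharlemann cycle. Its length $s$ satisfies $2\le s\le q$.

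The interior of $S$ may meet $T$ in circles. Surger $T$ along these, innermost first, always keeping the component that contains the edges of $S$. As $L$ is irreducible, the result is a Heegaard torus or a sphere. A sphere is excluded because $2\le s\le q$. So $S$ is a Scharlemann disk in a Heegaard solid torus.

Lemma~\ref{lem:disk} gives an arc in $Q$ between distinct boundary components. Slide its endpoints onto one meridian of $K$. They divide the meridian into two arcs, which wind $y$ and $q-y$ times in the $\theta$ direction for some $0<y<q$. Closing up along either arc gives a core, which a small perturbation makes transverse to the pages.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} (Simplicity Theorem)}\label{sec:proof}

Call a knot in $S^1\times S^2$ an \emph{iterated torus knot} if it is obtained from $S^1\times\{\mathrm{pt}\}$ by repeated cabling.

\begin{lem}\label{lem:coherent}
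Suppose that a braided core $c\subset X$ is an iterated torus knot in $K(\lambda)$. Then the solid torus $L-\N(c)$ has a meridian disk that $K$ crosses always in the same direction.
\end{lem}

\begin{proof}
If a knot in $S^1\times S^2$ has one L-space surgery, then all its non-trivial surgeries are L-spaces (\cite{RR}; see \cite[Proposition 2.1]{BS}). Some surgery on a cable is a non-trivial surgery on its companion \cite{Go}. By induction, all non-trivial surgeries on $c\subset K(\lambda)$ are L-spaces.

Fill $L-\N(c)$ along each of its longitudes. This turns $K$ into a twist family of knots $K_j\subset S^3$, with winding number at least $q\ge2$. The $\lambda$-surgery on $K_j$ is a non-trivial surgery on $c\subset K(\lambda)$, hence an L-space. Baker and Motegi show that if a twist family contains infinitely many knots with L-space surgeries, then its wrapping number equals its winding number \cite[Section 1.3]{BM}.
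\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:braided}, we may assume that a core $c$ is braided with $y$ strands, where $(m,y)$ is as in Lemma~\ref{lem:types}. In type G, $K$ is simple by Theorem~\ref{thm:G}. In the other types, $c$ is an iterated torus knot in $K(\lambda)$ by Theorem~\ref{thm:iterated}. Lemma~\ref{lem:coherent} and Theorem~\ref{thm:slide} then show that $K$ is simple.
\end{proof}

We fix this braided core $c$ for the rest of the paper.

\section{Plumbings and rulings}\label{sec:ruling}

\subsection{The core as a transverse knot.}
Fix either orientation of $L$. The contact structure $\xi$ of Theorem~\ref{thm:fibered} has the following contact form $\alpha$ \cite{BEV}. On $X$ it is $\eta+R\,d\theta$, where $d\eta$ is an area form on the pages and $R$ is large. On $\N(K)$ it is $\rho_1(r)\,d\psi+\rho_2(r)\,d\varphi$, where $(r,\varphi)$ are polar coordinates on the meridian disks, $\theta=q\varphi$, and $\rho_1'<0$ for $r>0$. For large $R$, the knot $c$ is positively transverse.

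We use rational self-linking numbers as in \cite{BE}. In a tight lens space, a transverse core has $sl<0$. It is determined, up to a contactomorphism smoothly isotopic to the identity, by $sl$ and its oriented knot type \cite[Theorems 2.1 and 5.1]{BE}. The knot type determines $sl$ modulo $2$. So each oriented core has at most one transverse representative with $sl>-2$, up to such contactomorphisms. We call it \emph{maximal}.

\begin{lem}\label{lem:maximal}
The core $c$ is maximal.
\end{lem}

\begin{proof}
Let $\xi'$ be the contact structure on $-L$ given by the same open book and co-orientation. On $X$, both $\xi$ and $\xi'$ are homotopic to the tangent planes of the pages, through plane fields transverse to $c$. Along $K$ their co-orientations are opposite. Hence their trivializations over a meridian disk of $K$ differ by two full twists on its boundary. The rational Seifert disk of $c$ has order $q^2$ and meets $K$ algebraically $yq$ times. Linking numbers change sign with the orientation, so
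\[|sl_\xi(c)+sl_{\xi'}(c)|=2y/q<2.\]
Both terms are negative, so both exceed $-2$.
\end{proof}

Let $P$ be the linear plumbing with boundary $L$, on spheres $C_1,\dots,C_N$ of squares $-a_i\le-2$, numbered so that $c$ is a meridian of $C_1$. For the two orientations of $L$, the continued fraction $[a_1,\dots,a_N]^-$ takes the two values $q^2/m$ and $q^2/(q^2-m)$.

By Giroux and Honda \cite{Gi,Ho}, $\xi$ is obtained by Legendrian surgery on a chain of unknots $\Lambda_1,\dots,\Lambda_N$. This gives $P$ a Stein structure. Let $\Lambda_0$ be a meridian of $\Lambda_1$ with $tb=-1$, oriented like $c$. Since $P$ is negative definite, $\Lambda_0$ has $tb>-1$ in $L$. The inequality $tb+|rot|<0$ of \cite[Theorem 2.1]{BE} then shows that its transverse push-off is maximal. The same holds after surgery on any initial subchain.

Write $E_P$ for the normal disk to $C_1$ bounded by $c$.

\begin{lem}\label{lem:filling}
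Let $I\subset\{1,\dots,N\}$. Suppose that the spheres $C_i$, $i\in I$, are oriented so that they intersect each other and $E_P$ non-negatively, and that $c_1(C_i)=2-a_i$ in the Stein structure. Then $P$ has a symplectic form with convex boundary $(L,\xi)$, for which these spheres and $E_P$ are symplectic, meet transversely and positively, and $\partial E_P=c$.
\end{lem}

\begin{proof}
Divide $I\cup\{0\}$ into maximal runs of consecutive integers. Surgery on the $\Lambda_i$, $i\in I$, gives a contact connected sum with one summand for each run. The first summand contains $\Lambda_0$ and may be $S^3$.

Each summand bounds the minimal resolution of a cyclic quotient singularity, or a ball. The resolution has the same $c_1$ as the Stein structure. A tight structure on a lens space is determined up to isotopy by its spin$^c$ structure \cite{Gi,Ho}, so the resolution is a convex filling of the summand. In the first resolution, a coordinate axis gives a symplectic disk. Its boundary is a core with $sl=-1/|H_1|$, which is maximal. We may therefore identify this boundary with the push-off of $\Lambda_0$.

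Join the resolutions by Weinstein $1$-handles, and attach Weinstein $2$-handles along the remaining $\Lambda_i$. Finally, identify the push-off of $\Lambda_0$ with $c$ by Lemma~\ref{lem:maximal}. All identifications are smoothly isotopic to the identity, so the result is $P$, and the surfaces lie in the required classes.
\end{proof}

\subsection{A closed ruled surface.}
Take a filling from Lemma~\ref{lem:filling}, extended by a collar so that its contact form is a constant multiple of $\alpha$. Attach a $2$-handle along $K$ with framing $\lambda$, following Eliashberg \cite{El}. Explicitly, the collar near $K$ is toric, with form $du\wedge d\psi+dv\wedge d\varphi$. Its boundary lies over a curve in $\{v\ge0\}$, along which $u$ increases as we approach $K$. Replace the end of this curve by the graph of a positive function of $u$ that lies above it and continues to a larger value $u_0$. Enlarge the moment image accordingly, and collapse the $\psi$-circles along $u=u_0$.

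The resulting manifold $Z_P$ has boundary $S^1\times S^2$, and its form is positive on the spheres. The edge $u=u_0$ is the cocore of the handle, a symplectic disk bounded by $K'$.

Do the same for $-L$ and its plumbing $P'$, keeping the orientation of the pages. After scaling, the two boundary forms are $\omega$ and $\omega+d\zeta$. Join $Z_P$ to $Z_{P'}$ by a neck $[0,1]\times S^1\times S^2$ with form $\omega+d(\chi(t)\zeta)+R\,dt\wedge d\theta$, where $\chi$ increases from $0$ to $1$. For large $R$ this is symplectic, as are the cylinders over $K'$ and $c$.

Smoothing corners, we obtain a closed symplectic manifold $Z$. It contains a symplectic sphere $D$, formed from the cocores, and a disjoint symplectic sphere $E$, formed from $E_P$ and $E_{P'}$. The spheres of the neck represent a class $F$ with
\[F^2=0,\qquad D\cdot F=q,\qquad E\cdot F=y.\]

We use tame almost complex structures $J$ that make $D$, $E$, and the spheres in a middle part of the neck holomorphic. By McDuff's theory (\cite{Mc}; see \cite{We2}), every point of $Z$ lies on a unique stable curve in class $F$. We call these curves \emph{fibers}, and all but finitely many are embedded spheres. For generic $J$, each singular fiber consists of two exceptional spheres. Hence $H_2(Z_P)$ is isomorphic to the lattice
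\[\mathcal L=\Z F\oplus\Z e_1\oplus\dots\oplus\Z e_N,\]
with $F\cdot\mathcal L=0$, $e_i\cdot e_j=-\delta_{ij}$, $c_1(F)=2$, and $c_1(e_j)=1$. Its exceptional classes are the $e_j$ and the $F-e_j$. By positivity of intersections, each pairs with $D$ to give a value in $[0,q]$.

\begin{defin}
A \emph{model} for $P$ consists of classes $x_1,\dots,x_N\in\mathcal L$ and homomorphisms $D,E\colon\mathcal L\to\Z$ such that
\begin{enumerate}
\item $x_i^2=-a_i$, $x_i\cdot x_{i+1}=\pm1$, and all other products vanish;
\item $D(F)=q$, $D(x_i)=0$ for all $i$, and $0<D(e_j)<q$ for all $j$;
\item $E(F)=y$, $E(x_1)=\pm1$, and $E(x_i)=0$ for $i>1$.
\end{enumerate}
A set $I$ is \emph{admissible} if, after changing the signs of some $x_i$, we have $E(x_i)\ge0$ for $i\in I$, and these $x_i$ together with some of the $e_j$ are the classes of the components of one fiber of a blown-up complex ruled surface.
\end{defin}

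\begin{lem}\label{lem:model}
Given a model, there is an isometry $H_2(Z_P)\cong\mathcal L$ that sends $C_i$ to $\pm x_i$ and respects $F$, $c_1$, $D$, and $E$.
\end{lem}

\begin{proof}
Orient the $C_i$ so that $C_i\mapsto x_i$ preserves products and $E$. Both $H_2(Z_P)/F$ and $\mathcal L/F$ are then unimodular overlattices of $H_2(P)$. They coincide, because the discriminant group $\Z/q^2$ has only one subgroup of order $q$. Lift the resulting isometry so that exceptional classes correspond.

The functional $E-\frac yqD$ vanishes on $F$, so it is determined by its values on the $C_i$. Since $E$ is integral and $\gcd(y,q)=1$, the two values of $D(e_j)$ agree modulo $q$. One lies in $[0,q]$ and the other in $(0,q)$, so they are equal. Hence $E$ agrees as well. Finally, $C_i-x_i$ is a multiple of $F$ on which $D$ vanishes.
\end{proof}

\begin{thm}[Ruling Theorem]\label{thm:ruling}
Suppose that $P$ has a model with a non-empty admissible set $I$. Then $Z$ can be chosen so that its fibers define a map $\pi\colon Z\to S^2$ with the following properties.
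\begin{enumerate}
\item Near the singular fibers, $J$ is integrable and $\pi$ is holomorphic. The spheres $D$ and $E$ are transverse to the components of these fibers, and $\pi$ restricts to a branched covering on each of $D$ and $E$.
\item One singular fiber $\Phi\subset Z_P$ is the fiber prescribed by $I$.
\item The other singular fibers in $Z_P$ are nodal, with classes $e_j$ and $F-e_j$. There is one for each $e_j$ that does not appear in a component of $\Phi$.
\end{enumerate}
If $P'$ also has a model with an admissible set, this can be arranged for both halves at once.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:model} to the Stein filling. It shows that $I$ satisfies the hypothesis of Lemma~\ref{lem:filling}. Now build $Z$ from the filling given by that lemma, and apply Lemma~\ref{lem:model} again. Choose $J$ generic subject to also making the $C_i$, $i\in I$, holomorphic. These spheres lie in fibers. Every other component of a singular fiber has negative square and $c_1\ge1$, so it is exceptional.

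By admissibility, $F=\sum_{i\in I}\mu_ix_i+\sum_{j\in S}\nu_je_j$, with positive coefficients and linearly independent terms. Let $A\subset Z_P$ be an exceptional component whose class is not among these $e_j$. It pairs non-negatively with every term, and $A\cdot F=0$. So it is orthogonal to all the terms. Fibers are connected, so a fiber containing some $C_i$ involves only the displayed terms. By independence it is the whole sum. The remaining singular fibers consist of exceptional spheres, two each since $c_1(F)=2$. This gives (2), and (3) follows by counting $b_2$.

By genericity, $D$, $E$, and the singular fibers form a positive normal crossing configuration. After a small isotopy we can choose $J$ to preserve this configuration, to be integrable near the singular fibers, and to be generic elsewhere off the neck (see \cite[Section 1.2]{MO}). This gives (1). The base is a sphere because $E$ maps onto it.
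\end{proof}

\section{$L(q^2,m)$ with $m=yq+1$}\label{sec:G}

In this section $c$ has type G.

\begin{lem}\label{lem:gamma}
Some curve $\gamma$ in a page lies on a Heegaard torus of $L$, with winding number $q$ in both solid tori.
\end{lem}

\begin{proof}
Write $q/y=[b_1,\dots,b_r]^-$ and $q/(q-y)=[b_1',\dots,b_s']^-$. Then
\[q^2/m=[b_1,\dots,b_r,2,b_s',\dots,b_1']^-.\]
There is a fiber of a blown-up ruled surface that is a chain $B_r,\dots,B_1,A,B_1',\dots,B_s'$, with squares $-b_i$, $-1$, $-b_j'$. It results from one blow-up, with class $e_1$, followed by blow-ups at nodes. The multiplicities of $A$ and $B_1$ are $q$ and $y$. Adjoin one more basis vector $e$, and take the classes
\[B_1,\dots,B_r,\ e_1-e,\ B_s',\dots,B_1'.\]
On the span of the fiber components, let $D$ and $E$ be the coefficients of $A$ and $B_1$. Set $D(e)=D(e_1)$ and $E(e)=E(e_1)$. This is a model, and the classes other than $e_1-e$ form an admissible set. By induction on the blow-ups, the coefficients of two adjacent components in $F$ and $e_1$ form a unimodular matrix. Thus $yD(e)-qE(e)=\pm1$.

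Apply Theorem~\ref{thm:ruling}. The disks $D\cap Z_P$ and $E\cap Z_P$ each meet $\Phi$ in a single point. By the Riemann--Hurwitz formula they have no other branch points. So $Z_P$ is obtained from a plumbing neighborhood of $\Phi$, which $D$ and $E$ meet in normal disks, by attaching one $2$-handle along the vanishing cycle of the nodal fiber.

Deleting the normal disk to $A$ from the plumbing leaves boundary $L_1\#L_2$. Here each $L_i$ is a lens space of order $q$, and the normal disk to $B_1$ is bounded by a core of $L_1$. Let $\gamma$ be the vanishing cycle, viewed in a page of $X$. We conclude that a surgery on $\gamma$ turns $L$ into $L_1\#L_2$, and turns $W=L-\N(c)$ into $(S^1\times D^2)\#L_2$.

The curve $\gamma$ encloses $D(e)$ longitudes of $K$ and $E(e)$ meridians of $c$. Its winding number in $W$ is therefore $|yqD(e)-q^2E(e)|=q$. By Scharlemann \cite{Sc}, a knot in a solid torus that lies in no ball and has a reducible surgery is a cable, and the slope is the cabling slope. Comparing prime summands, $\gamma$ is a $q$-fold cable of a knot with a non-trivial solid torus surgery. That knot is a closed braid by Gabai \cite{Ga2}. It has winding number one, so it is the core of $W$.

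Thus $\gamma$ lies on a Heegaard torus, and the surgery slope is the torus framing. The orders of $L_1$ and $L_2$ are the two winding numbers.
\end{proof}

\begin{thm}\label{thm:G}
If $c$ has type {\rm G}, then $K$ is simple.
\end{thm}

\begin{proof}
Take $\gamma$ disjoint from $Q$. Its complement in the Heegaard torus is an essential annulus $T\subset L-\N(\gamma)$. Isotope $T$ to meet $K$ minimally, in $t$ points. If $t=0$, then some core $c''\subset X$ satisfies $q[c'']=\pm[\gamma]$ in $H_1(X)$, so $c''\cdot Q=0$. This is impossible, as $c''\cdot Q$ is prime to $q$.

So $t>0$. By minimality, we can arrange that no arc or circle of $Q\cap T$ is trivial in $Q$. There are then two Scharlemann cycles $S$ and $S^*$, and both are Scharlemann disks.

Let $S$ have length $s$, with corners along $h$ and labels $1,2$. Its edges do not lie in a disk. Together with the bigons between parallel edges, they therefore have an essential annulus $T_0\subset T$ as a neighborhood. Let $U$ be a neighborhood of $T_0\cup h\cup S$ in the Heegaard solid torus containing $S$. Its frontier is an incompressible annulus, hence boundary parallel. Killing the core of $T_0$ in $H_1(U)$ leaves $\Z/s$, so $U$ is not the region of parallelism. Hence $U$ is a Heegaard solid torus and $s=q$. (Compare \cite[Lemma 3.5]{GLL}.) Likewise $S^*$ has length $q$.

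It follows that $S'=\overline{Q-S}$ is a disk, and that $S^*$ has a corner on each corner of $S'$. So every edge of the graph is parallel in $Q$ to an edge of $S$. In each parallel family, the $i$th edge out from $S$ has labels $1-i$ and $2+i$, and all labels arise in this way.

Choose two edges of $S$ that form a core of $T_0$. The $i$th edges of their families form a curve homotopic to that core in $L-\gamma$, so it cannot lie in a bigon of $T_0$. Hence $T_0$ meets $K$ only at the points $1$ and $2$. Thus $U\cap K=h$ and $U\cap Q=S$. Now $S$ and $S'$ are Scharlemann disks on the two sides of $\partial U$, and Lemmas~\ref{lem:disk}(1) and~\ref{lem:criterion} apply.
\end{proof}

\section{The core as a knot in $S^1\times S^2$}\label{sec:iterated}

\begin{thm}\label{thm:iterated}
If $c$ has any type other than {\rm G}, then it is an iterated torus knot in $K(\lambda)$.
\end{thm}

The pair $(K(\lambda),c)$ is determined by its monodromy, a mapping class of the sphere with $y$ marked points. If $y\le3$, then the monodromy is periodic and $c$ is a torus knot. So assume $y\ge4$. In particular, $k\ge2$ in types III and IV.

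\subsection{Models.}
Table~\ref{tab} lists the models we need. Modulo $F$, they are Lisca's lattice embeddings \cite{Li}. The basis vectors $e_j$ are called $a,b,f_i,g_i$, and the indices in each row run from $1$ to the largest value shown. We write $\bff=\sum f_i$ and $\bfg=\sum g_i$. The symbol $f_{1\to j}$ stands for the possibly empty string $f_1-f_2,\dots,f_{j-1}-f_j$, and $f_{j\to1}$ stands for the same classes in the opposite order. The values of $D$ and $E$ are given on $(a,b,f_i,g_i)$. The entry $\delta$ means $1$ for $i=1$ and $0$ otherwise.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{rlp{9.8cm}}
\hline
1 & V$_+$ & $f_{1\to k}$,\ $f_k-a-b$,\ $\ul{F-b-\bfg}$,\ $b-a$,\ $g_y-b-\bff$,\ $\ul{g_{y\to1}}$\\
&& $D=(1,1,2,2k+1)$,\quad $E=(0,0,\delta,1)$\\ \hline
2 & V$_-$ & $f_{1\to k}$,\ $f_k+a-b-g_1$,\ $\ul{g_{1\to y-1}}$,\ $\ul{g_{y-1}-a-b}$,\ $a-\bff$,\ $\ul{F-a-\bfg}$\\
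&& $D=(2k,1,2,2k+1)$,\quad $E=(1,0,\delta,1)$\\ \hline
3 & III$_+$ & $g_{1\to n}$,\ $\ul{F-b-g_n-\bff}$,\ $\ul{b-a}$,\ $b-\bfg$,\ $\ul{f_k-a-b}$,\ $\ul{f_{k\to1}}$\\
&& $D=(n,n,2n,1)$,\quad $E=(1,1,2,\delta)$\\ \hline
4 & IV$_-$ & $b-\bfg$,\ $\ul{b-a}$,\ $\ul{F-b-g_1-\bff}$,\ $g_{1\to l}$,\ $\ul{f_k-a-b-g_l}$,\ $\ul{f_{k\to1}}$\\
&& $D=(l,l,n,1)$,\quad $E=(1,1,2,0)$\\ \hline
5 & S$_+$ & $f_{1\to k}$,\ $\ul{F-a-b-f_k}$,\ $F-b-\bfg$,\ $\ul{a-b}$,\ $b-g_1-\bff$,\ $g_1-g_2$\\
&& $D=(2k+1,2k+1,1,k+1)$,\quad $E=(2,2,\delta,1)$\\ \hline
6 & S$_-$ & $b-g_2-\bff$,\ $\ul{a-b}$,\ $F-b-\bfg$,\ $\ul{F-a-b-f_1}$,\ $f_{1\to k-1}$,\ $g_2-g_1-f_{k-1}$\\
&& $D=(2k,2k,1,k+i-1)$,\quad $E=(2,2,0,1)$\\ \hline
7 & III$_-$ & $a-\bfg$,\ $\ul{F-a-\bff}$,\ $b-a-g_1$,\ $g_{1\to n-1}$,\ $f_k-a-b-g_{n-1}$,\ $\ul{f_{k\to1}}$\\
&& $D=(n-1,n,2n,1)$,\quad $E=(1,1,2,0)$\\ \hline
8 & III$_-$ & $g_{1\to n-1}$,\ $\ul{f_{k-1}-f_k-g_{n-1}}$,\ $\ul{f_{k-1\to1}}$,\ $f_1-a-b$,\ $f_k-b-\bfg$,\ $b-a$,\ $\ul{F-b-\bff}$\\
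&& $D=(n,n,2n,1)$ except $D(f_k)=2n-1$,\quad $E=(1,1,2,\delta)$\\ \hline
9 & IV$_+$ & $f_k-b-\bfg$,\ $f_1-a-b$,\ $\ul{f_{1\to k-1}}$,\ $\ul{f_{k-1}-f_k-g_1}$,\ $g_{1\to l-1}$,\ $b-a-g_{l-1}$,\ $\ul{F-b-\bff}$\\
&& $D=(l,l+1,n,1)$ except $D(f_k)=n-1$,\quad $E=(1,1,2,0)$\\ \hline
10 & IV$_+$ & $g_{1\to l}$,\ $a-b-g_l$,\ $\ul{F-b-\bff}$,\ $b-\bfg$,\ $f_k-a-b$,\ $\ul{f_{k\to1}}$\\
&& $D=(l+1,l,n,1)$,\quad $E=(1,1,2,\delta)$\\ \hline
\end{tabular}
\medskip
\caption{The classes $x_1,\dots,x_N$, with an admissible set underlined.}\label{tab}
\end{table}

The Euclidean algorithm shows that the numbers $-x_i^2$ are the continued fraction coefficients of $q^2/m$ in rows 4, 6, 7, 9, and of $q^2/(q^2-m)$ in the other rows. The remaining conditions on a model can be read off directly.

The underlined classes are proper transforms under an iterated blow-up of one fiber. The other components of that fiber are the basis vectors that occur in underlined classes only with a minus sign. Expressing $F$ in terms of the components gives the following multiplicities:
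\begin{itemize}
\item $g_y$ in row 1, and $a$ in rows 2--4, have multiplicity $y$;
\item $b$ in rows 5--6 has multiplicity $2$;
\item $f_k$ in rows 7--10 has multiplicity $k$.
\end{itemize}

For type III$'$, use rows 7 and 8 with $n=2$ and with $E$ replaced by $D-E$. In row 8, change the admissible set to $F-b-\bff$, $f_1-a-b$, and $f_{i+1}-f_i$ for $1\le i\le k-2$. In this fiber $b$ has multiplicity $k$.

\subsection{Rows 1--6.}
Apply Theorem~\ref{thm:ruling}. The monodromy of $c$ is the product of the local monodromies of $E$ around the critical values in the disk $\pi(Z_P)$. The disk $E\cap Z_P$ has total ramification $y-1$. Every nodal fiber has a component meeting $E$ at most once. Its Dehn twist is therefore trivial on the sphere with $y$ marked points.

In rows 1--4, $E$ meets $\Phi$ once, on the component of multiplicity $y$. This accounts for all the ramification, so the monodromy is the local one at $\Phi$. Blow $\Phi$ down to a smooth fiber. Then $E$ becomes an irreducible germ of a complex curve, and its Puiseux expansion shows that $c$ is an iterated torus knot.

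In rows 5--6, $y=4$ and $E$ meets $\Phi$ in two points of the component $b$. After blowing down, the two branches have equations $\pi=\lambda_iz^2+\cdots$, with $\lambda_1,\lambda_2$ distinct and non-zero. The local monodromy is thus a rotation $\iota$ of order two, permuting the marked points in pairs. There is one further simple branch point, so the monodromy is $\iota\sigma$ for a half twist $\sigma$. The involution $\iota$ fixes the isotopy class of every essential curve on the four-punctured sphere. So $\iota\sigma$ fixes the curve surrounding the arc of $\sigma$. Hence $c$ is a satellite whose pattern and companion are $2$-strand braids, and it is an iterated torus knot.

\subsection{Rows 7--10.}
In types III$_-$, III$'$, and IV$_+$ we have models for both $P$ and $P'$. Apply Theorem~\ref{thm:ruling} to both, obtaining fibers $\Phi$ and $\Phi'$. We will find a second ruling of $Z$ for which $E$ is a section.

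Blowing down all the basis vectors $e$ of both halves leaves a sphere bundle over $S^2$. So there is a rational class $\Sigma$ with $\Sigma^2=\Sigma\cdot e=0$, $\Sigma\cdot F=1$, and $c_1(\Sigma)=2$, and $2\Sigma$ is integral. Write $E=y\Sigma+\beta F-\sum E(e)\,e$. The adjunction formula reads
\[(y-1)(\beta-1)=\sum\binom{E(e)}2.\]
Exactly $y-1$ of the values $E(e)$ equal $2$, and the rest are $0$ or $1$. So $\beta=2$. If $y$ is odd, it follows that $\Sigma$ is integral. In type III$'$, the same formula for $D$ reads $4k(\beta_D-1)=12k$. As $q$ is odd, $\Sigma$ is again integral. Thus $Z$ is a blow-up of $S^2\times S^2$.

Let $\mathcal E$ consist of the classes $f_1,\dots,f_k$ of both halves, except that in type III$'$ we replace $f_k$ by $b$ in row 8. Put
\[H=k\Sigma+F-\sum_{e\in\mathcal E}e.\]
Then $H^2=0$, $H\cdot F=k$, and $H\cdot E=1$. In each of $\Phi$ and $\Phi'$, the class $H$ has product $1$ with the component of multiplicity $k$ named above, and is orthogonal to the other components.

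The manifold $Z$ is deformation equivalent to an algebraic blow-up of $\mathbb P^1\times\mathbb P^1$ at general points. There $H$ is represented by the proper transform of the graph of a rational function of degree $k$. Hence $H$ pairs non-negatively with all exceptional classes, and a stable $J$-sphere in class $H$ passes through every point of $Z$.

By genericity, a simple $J$-sphere of negative square is exceptional or one of the underlined spheres. So, by the light cone lemma, $H$ pairs non-negatively with all $J$-spheres. Every component of a stable sphere in class $H$ is therefore orthogonal to $H$, and is either in class $H$ or of negative square. As for $F$, it follows that embedded spheres in class $H$ foliate the complement of finitely many reducible curves.

On each leaf, $\pi$ is a branched covering of degree $k$, totally ramified at $\Phi$ and at $\Phi'$. So it is unramified over the neck. Choose a generic level $S^1\times S^2$ of the neck. The reducible curves meet it in a closed braid disjoint from $c$. The leaves cut out a foliation of the complement of that braid by circles, each transverse to the spheres and meeting each sphere $k$ times. The first return map has order $k$, so it extends over the punctures to a rotation of $S^2$. The circles therefore extend to a Seifert fibration of $S^1\times S^2$ whose fibers are torus knots.

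Each leaf meets $E$ exactly once, transversely. So $c$ projects to an embedded circle in the base of this fibration. This circle bounds a disk with at most one cone point. Hence $c$ lies on the boundary of a neighborhood of a fiber, and it is an iterated torus knot. This proves Theorem~\ref{thm:iterated}.\qed

\section{Removing intersections with a meridian disk}\label{sec:slide}

\begin{thm}\label{thm:slide}
Suppose that $c$ has a type other than {\rm G}, and that $K$ crosses a meridian disk $\Delta$ of $L-\N(c)$ always in the same direction. Then $K$ is simple.
\end{thm}

\subsection{A Heegaard torus meeting $K$ twice.}
We begin as in \cite{Ga2}. Let $Q_c=Q-\N(c)$, and put the boundaries of $Q_c$ and the punctured disk $\Delta$ in minimal position. The intersection points on $\partial\N(K)$ all have one sign, which we call positive. Those on $\partial\N(c)$ all have the other sign. So every arc of $Q_c\cap\Delta$ joins a puncture to $\partial\Delta$. Counting endpoints, the number of punctures is
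\[w=yq.\]

Each puncture is the center of a star with $q$ legs. An outermost star has its endpoints consecutive on $\partial\Delta$. Let $\Delta_0\subset\Delta$ be a half-disk containing this star and no other arcs. Then $U=\N(c)\cup\N(\Delta_0)$ is a Heegaard solid torus that meets $K$ in a trivial arc. Let $W$ be its complement and $h=K\cap W$. By Lemma~\ref{lem:criterion}, it suffices to find a meridian disk of $W$ disjoint from $h$.

Replace $\Delta$ by $\Delta\cap W$, and let $R=Q_c\cap W$. They have the following properties, which we will maintain.
\begin{itemize}
\item $R$ is a connected incompressible planar surface in $W-\N(h)$.
\item $\partial R$ consists alternately of coherently oriented strands along $h$ and of \emph{edges} in $\partial W$. The edges run from the terminal point $z_+$ of $h$ to its initial point $z_-$.
\item $h$ crosses $\Delta$ positively in $u$ points, and each edge crosses $\partial\Delta$ in only one direction.
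\end{itemize}
The \emph{weight} of an edge is its algebraic intersection with $\partial\Delta$. The punctured disk $\Delta$ is incompressible because its punctures are coherent. So we may always assume that no circle of $R\cap\Delta$ is trivial in either surface.

Initially $u=w-1$, and $\partial R$ has one component for each of the $y$ meridians of $c$ in $\partial Q_c$. Such a meridian meets the original $\partial\Delta$ in $q^2$ points. If $s$ legs of the outermost star end on it, then they end at positions
\[0,\ m,\ \dots,\ (s-1)m\pmod{q^2}.\]
Here $s=\lceil q/y\rceil$ for $(q\bmod y)$ of the components, which we call \emph{long}, and $s=\lfloor q/y\rfloor$ for the rest. The edges correspond to the gaps between adjacent positions. A gap of length $g$ gives an edge of weight $1-g$.

\begin{lem}\label{lem:slide}
Suppose that $u\ge1$, and that at most one component of $\partial R$ has no edge of negative weight. Then we can isotope $\Delta$ so that $u$ decreases by one and every weight increases by one.
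\end{lem}

\begin{proof}
Regard the arcs of $R\cap\Delta$ as a graph on the capped-off surface $R$, directed from positive to negative points. We use an index count as in \cite{GL}. Call a corner \emph{mixed} if its two ends have opposite signs. Give a vertex the index $1-\frac12\#\{\text{mixed corners}\}$, and a face $S$ the index $\chi(S)-\frac12\#\{\text{unmixed corners}\}$. The indices sum to $2$. By hypothesis the vertices contribute at most $1$. So some disk face $S$ has only mixed corners.

Along the oriented boundary $\partial R$, these corners all go from a positive point to a negative one, or all go the other way. By symmetry assume the former. A negative point lies on an edge of negative weight. If the preceding point is positive, it must be the last puncture of $h$. So $S$ is a Scharlemann disk for the last subarc of $h$ in the ball obtained by cutting $W$ along $\Delta$. Its length must be one. Isotoping $\Delta$ across $S$ removes the last puncture and pushes $\partial\Delta$ across $z_+$.

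It remains to tighten the edges. Cut $\partial W$ along the old $\partial\Delta$ to get an annulus, which the negative edges cross from left to right. Let $\Omega$ be the union of its right boundary, the initial segments of the negative edges, and the disks these segments cut off. Every other segment of an edge ends on the left boundary or at $z_-$, and $z_-$ is joined to the left boundary. So these disks contain neither $z_-$ nor any other segment.

The new $\partial\Delta$ is therefore isotopic, in the complement of $z_\pm$, to the frontier of $\N(\Omega)$. This curve crosses each negative edge once less than before, and each other edge once more. All crossings on an edge again have the same sign.
\end{proof}

After repeated slides, a gap of length $g$ has weight $w-u-g$. So we reach $u=0$ provided that \emph{all components but at most one have a gap of length at least $w$}. A component that is not long has such a gap, since $q^2/\lfloor q/y\rfloor\ge w$.

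\subsection{Proof of Theorem~\ref{thm:slide}.}
Let $s=\lceil q/y\rceil$.

\medskip\noindent{\bf Types $0$, III$_+$, III$'$, V$_+$, S$_-$, and IV$_+$ with $k=1$.} Here $q\equiv1\pmod y$, so at most one component is long.

\medskip\noindent{\bf Types III$_-$, IV$_-$, S$_+$.} Here $w\le m\le y(q+1)$. Since $(s-1)y\le q-1$, we have $(s-1)m<q^2$. So each long component has a gap of length $m\ge w$.

\medskip\noindent{\bf Type V$_-$.} Here $s=2k+1$, $m=2w-y$, and $sm=2q^2+q-1$. The positions go twice around the circle, and the first one after $0$ is
\[(k+1)m-q^2=w+\tfrac12(q-1-y)\ge w.\]

\medskip\noindent{\bf Type IV$_+$ with $k\ge2$.} Here $q=ly+k$, $m=w-y$, and $s=l+1\ge3$. There are $k$ long components and $k+1$ others. In each component all gaps but one have length $m$. The remaining gap has length $q^2-lm$ in a long component, and $q^2-(l-1)m$ in the others. Accordingly the edges form three parallel families $\tau_0,\tau_+,\tau_-$, whose complement in $\partial W$ is a hexagon.

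Lemma~\ref{lem:slide} applies until $u=y$. The three weights are then $0$, $N_+$, and $-N_-$, where
\[N_+=kq-k-1,\qquad N_-=N_++q+1\le2N_+.\]
We now boundary compress $R$, banding an edge of $\tau_+$ to an edge of $\tau_-$ across a complementary region (compare \cite[Lemma 2.5]{GLL}). This merges two boundary components. It replaces the two edges by an edge of $\tau_0$ and an edge in a diagonal family $\tau_*$ of the hexagon, of weight $N_+-N_-=-(q+1)$. Once $\tau_*$ is present, the four families cut $\partial W$ into two quadrilaterals. In each of them $\tau_+$ is opposite $\tau_-$, so further such bandings have the same effect.

We claim that such a compression is available as long as $\tau_+$ is non-empty. The curve $\partial\Delta$ misses $\tau_0$. Collapse $\tau_0$ to a point, and isotope $\partial\Delta$ and the other edges to closed geodesics in a flat torus. This also tightens $\tau_*$. The crossings with each family are then equally spaced along $\partial\Delta$. There are always $k+1$ negative edges, each crossed at most $2N_+$ times. So $\partial\Delta$ has at most $2(k+1)<q$ consecutive negative points.

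In $\Delta$, the arcs of $R\cap\Delta$ form chords, and stars whose $q$ legs end at negative points. An outermost one cannot be a star, by the bound just found. It is therefore a chord, and it cuts off a boundary compressing disk. The band joins points of opposite signs, so it joins two sides that are oriented the same way around a complementary region. These sides must be $\tau_+$ and $\tau_-$. This proves the claim.

After $k$ compressions, every component of $\partial R$ has an edge of weight at most $-(q+1)<-y$. Applying Lemma~\ref{lem:slide} another $y$ times gives $u=0$.\qed

\end{document}
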